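\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\delta}
\newcommand{\p}{\partial}
\newcommand{\re}{\text{\rm Re}\,}
\newcommand{\W}{\Omega}
\newcommand{\z}{\zeta}
\newcommand{\norm}[1]{\left\| #1\right\|}
\newcommand{\set}[1]{\left\{ #1\right\}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Kobayashi metric]
{Asymptotic Behavior of the Kobayashi Metric in Tangential Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that at every pseudoconvex boundary point of finite type, the Kobayashi metric of a fixed vector has a growth exponent along the normal. We then construct a bounded pseudoconvex domain with smooth real algebraic boundary where this exponent is transcendental. Hence no estimate of Catlin's form holds for general domains of finite type.
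\end{abstract}

\maketitle

\section{Introduction}

Sharp boundary estimates for the Kobayashi metric are known on a few classes of pseudoconvex domains, through the work of Graham \cite{Graham}, Catlin \cite{Catlin}, Yu \cite{Yu} and Lee \cite{Lee}, among others. Here we consider arbitrary points of finite type in the sense of D'Angelo.

\begin{definition}
For a domain $\W\subset\C^n$, a point $z\in\W$ and a vector $X\in\C^n$, the Kobayashi metric $F_K(z,X)$ is the infimum of $1/t$ over all holomorphic maps $\phi$ of the unit disc $\D$ into $\W$ with $\phi(0)=z$ and $\phi'(0)=tX$, $t>0$.
\end{definition}

Suppose that $\W$ is smoothly bounded and pseudoconvex. Fix $P\in\p\W$, let $\nu$ be the outward unit normal there, and write $P_\dd=P-\dd\nu$. We are interested in the size of $F_K(P_\dd,X)$ for a fixed $X$ and small $\dd>0$.

Forn\ae ss and Lee \cite{FL} showed that the estimate $F_K(P_\dd,\nu)\ge C/\dd$ can fail at a point of infinite type. On domains of finite type, Edigarian \cite{Ed1} recently proved it up to a logarithmic factor. So on these domains the exponent in the normal direction is always $1$.

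The exponent in a complex tangential direction depends on the boundary. In the classical cases one has
\begin{equation}\label{known}
F_K(P_\dd,X)\approx \dd^{-1/m}.
\end{equation}
Here $m=2$ at a strongly pseudoconvex point \cite{Graham}, $m$ is the type in $\C^2$ \cite{Catlin}, and $m$ is the order of contact of the complex line in the direction $X$ on a convex domain \cite{Lee}. At an $h$-extendible point, $m$ is an entry of the multitype \cite{Yu}. Outside these classes much less is known. For example, the Kobayashi and Carath\'eodory metrics need not be comparable \cite{Ed2}.

This leaves two questions. Is there a growth exponent at every point of finite type? If so, is it given by an order of contact, or by some other finite algebraic expression in the Taylor coefficients of the boundary?

We answer the first question positively. At every point of finite type, and for every $X\ne0$, there is a number $\lambda(P,X)$ such that
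\begin{equation}\label{power}
F_K(P_\dd,X)=\dd^{-\lambda(P,X)+o(1)}.
\end{equation}

The answer to the second question is negative, even for smoothly bounded domains of the form
\begin{equation}\label{form}
\W=\Big\{(z,w)\in\C^{n-1}\times\C:\ \re w+|w|^2+c\sum_j|E_j(z)|^2<0\Big\},
\end{equation}
where $c>0$ is rational and the $E_j$ are finitely many polynomials with integer coefficients vanishing at $0$. For these domains and $P=0$ we prove the following.
\begin{itemize}
\item The exponent $\lambda(P,X)$ can be transcendental.
\item Every real number field is generated by such an exponent.
\item No algorithm decides whether $\lambda(P,X)$ equals a given rational number.
\end{itemize}

Catlin's estimate and its extensions compare $F_K$ with an expression built from finitely many derivatives of the defining function by algebraic operations, absolute values, maxima and minima. On a domain (\ref{form}), any such expression is a semialgebraic function of $\dd$, so it has a rational exponent. Hence there is no estimate of this kind for general domains of finite type, even with logarithmic or other factors of size $\dd^{o(1)}$. The dimension in our examples is very large, and we do not know whether an irrational exponent occurs in $\C^3$.

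The idea of the construction is to force a large analytic disc to carry out a computation. The disc splits into concentric annuli, on each of which the relevant functions are close to monomials. Passing from one annulus to the next is one step of the computation, and the result determines how large the disc can be. This is in the spirit of computation by piecewise linear flows \cite{AMP}. Our tools are Skoda's division theorem \cite{Skoda} and Berkovich's tree of balls \cite{Berk}.

In section 2 we prove (\ref{power}). In section 3 we associate a domain with a simple kind of program and compute its exponent. In section 4 we choose the programs.

\section{Existence of the exponent}

\begin{theorem}\label{exists}
Let $\W\subset\subset\C^n$ be a smoothly bounded pseudoconvex domain, let $P\in\p\W$ be of finite type, and let $X\neq 0$. Then the limit
$$
\lambda(P,X)=\lim_{\dd\to0}\frac{\log F_K(P_\dd,X)}{\log(1/\dd)}
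$$
exists.
\end{theorem}

\begin{proof}
Let $r$ be a defining function with $\norm{\nabla r(P)}=1$. We use two known facts. First, for some $\eta>0$ there is a negative plurisubharmonic function on $\W$ comparable to $-|r|^\eta$ \cite{DF77}. Second, for some $\epsilon>0$,
\begin{equation}\label{cho}
F_K(z,Y)\gtrsim\norm Y|r(z)|^{-\epsilon}\quad\text{for all $z\in\W$ near $P$ and all $Y$}.
\end{equation}
For this see \cite[section 3]{Ed1}, and compare \cite{Cho} and, for real analytic boundaries, \cite{DF79}. As in \cite{Ed1}, we will replace both $r$ and the discs by Taylor polynomials.

Let $\phi:\D\to\W$ be holomorphic with $\phi(0)=P_\dd$. The first fact gives $\int_\D|r\circ\phi|^\eta\lesssim\dd^\eta$. Since $r\circ\phi$ is uniformly Lipschitz on $|\z|\le3/4$, it follows that $|r\circ\phi|\lesssim\dd^{\eta/(2+\eta)}$ on $|\z|\le1/2$. By (\ref{cho}), $\norm{\phi'}\lesssim|r\circ\phi|^\epsilon$ there, as long as $\phi$ stays near $P$. Hence there is a rational $\theta\in(0,1/2)$, independent of $\phi$, such that for small $\dd$
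\begin{equation}\label{small}
\norm{\phi(\z)-P}\le\dd^{2\theta},\quad |\z|\le1/2.
\end{equation}

Let $r_k$ be the Taylor polynomial of $r$ at $P$ of an order $k>1/\theta$. For $d\ge1$, let $R_d(\dd)$ be the supremum of those $t>0$ for which there is a polynomial map $\phi$ of degree at most $d$ with
\begin{equation}\label{poly}
\phi(0)=P_\dd,\quad \phi'(0)=tX,\quad r_k\circ\phi<0\ \text{ and }\ \norm{\phi-P}\le\dd^\theta\ \text{ on }\D.
\end{equation}
By the Tarski--Seidenberg theorem, $R_d$ is a semialgebraic function of $\dd$. It is positive and finite for small $\dd$, so $R_d(\dd)\approx\dd^{\lambda_d}$ for a rational number $\lambda_d$.

Put $R(\dd)=1/F_K(P_\dd,X)$. Near $P$ we have $r(z-\dd\nu)\le r(z)-\dd/2$. Also $r-r_k=o(\dd)$ within distance $2\dd^\theta$ of $P$. So if $\phi$ satisfies (\ref{poly}), then $\phi-\dd\nu$ is a disc in $\W$. This gives
$$
R_d(\dd)\le R(2\dd).
$$

Conversely, let $\phi$ be a disc in $\W$ with $\phi(0)=P_\dd$ and $\phi'(0)=tX$. Let $\phi_d$ be the Taylor polynomial of degree $d$ of $\phi(\dd^{1/d}\z)$. The remainder is $O(\dd^{1+1/d})$ on $\D$. By (\ref{small}), $\phi_d-\dd\nu$ satisfies (\ref{poly}) with $2\dd$ and $\dd^{1/d}t$ in place of $\dd$ and $t$. So for small $\dd$,
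$$
\dd^{1/d}R(\dd)\le R_d(2\dd).
$$
Therefore the upper and lower limits of $\log R(\dd)/\log\dd$ both lie in $[\lambda_d-1/d,\lambda_d]$. Since $d$ is arbitrary, they are equal, and
\begin{equation}\label{limit}
\lambda(P,X)=\lim_{d\to\infty}\lambda_d. \qedhere
\end{equation}
\end{proof}

\section{Construction of a domain from a program}

\begin{definition}
A \emph{program} consists of the following data.
\begin{enumerate}
\item A finite oriented graph, with a vertex $o$ at which no edge ends. The underlying unoriented graph has no loops, multiple edges or triangles.
\item A vector $u^0\in\Z^k$ with first coordinate $1$, and an integer $B\ge1$.
\item For each edge, a weight $b\in\set{1,2,3,4}$, a matrix $A\in GL_k(\Q)$ with first row $(1/2,0,\dots,0)$, and a test. The test is either $\ell(u)=0$ or $\ell(u)>0$, where $\ell$ is a linear form with integer coefficients, possibly zero.
\end{enumerate}
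\end{definition}

A \emph{walk} starts at $o$ in the state $(u,s)=(u^0,0)$, and may cross edges in either direction. A forward crossing changes the state by
\begin{equation}\label{step}
(u,s)\longmapsto(Au,\ s+bu_1^2),
\end{equation}
and a backward crossing changes it by the inverse map. Thus $u_1=2^{-j}$, where $j$ is the number of forward crossings minus the number of backward ones. The walk is \emph{admissible} if at every crossing, the vector $u$ at the tail of the edge passes the test of that edge.

A \emph{run} is an infinite admissible forward walk whose states $(u^j,s_j)$ satisfy $\norm{u^j}_\infty\le B2^{-j}$, and which passes each strict test with $\ell(u^j)\ge2^{-j}$. Its \emph{value} is $\lim s_j$.

\begin{prop}\label{main}
From a program one can effectively construct integers $K\ge7$ and $N\ge1$, a smoothly bounded pseudoconvex domain $\W$ of the form {\rm(\ref{form})}, and a coordinate vector $X$ complex tangential at $P=0$, with the following properties. Let
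$$
f(\sigma)=\frac{K-\sigma}{2N\,(3(K-\sigma)+1)}.
$$
\begin{enumerate}
\item[(a)] If $\sigma\le6$ and every admissible walk ends with $s\le\sigma$, then $\lambda(P,X)\ge f(\sigma)$.
\item[(b)] If there is a run with value $\sigma$, then $\lambda(P,X)\le f(\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
\noindent{\bf Registers and conditions.}
\medskip

To each vertex $i\ne o$ we attach variables $g,g^*,e_1,e_1^*,\dots,e_k,e_k^*$, called its registers. A starred variable stands for an approximate inverse. In a monomial, a negative power of a variable always means the corresponding positive power of the starred variable. The registers of $o$ are the following monomials in three variables $x,e,e^*$:
$$
g=xe^{-K},\qquad e_l=e^{u_l^0},\qquad e_l^*=e^{-u^0_l}.
$$
There is no register $g^*$ at $o$.

We now list polynomials in the registers, called \emph{conditions}. Each belongs to a pair of vertices $(i,i')$.
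\begin{itemize}
\item For $i=i'$: the polynomials $g$ and $e_le_l^*-1$, and also $gg^*-1$ if $i\ne o$.
\item For an edge from $i$ to $i'$, with primes marking the registers of $i'$ and with $n_0$ a common denominator of the entries of $A$: the polynomials
$$
(g')^{-1}g^2e_1^{2b}-1,\qquad (e_l')^{-n_0}\prod_p e_p^{\,n_0A_{lp}}-1\quad(1\le l\le k).
$$
If $\ell(u)=\sum\ell_pu_p$, we add $\prod e_p^{\ell_p}-1$ when the test is $\ell=0$, and $\prod e_p^{\ell_p}$ when the test is $\ell>0$.
\item For distinct vertices that are not adjacent: the constant $1$.
\end{itemize}
Let $q$ be an integer larger than the degree of every condition in the registers, and put
$$
C=2B+44,\quad M=(4q+12)C+6,\quad m=192M+16,\quad K=32M+C+7.
$$

\medskip
\noindent{\bf Construction of $\W$.}
\medskip

For each $i\ne o$ we introduce a variable $\chi_i$ and, for each register $h$ of $i$, a variable $G_h$. We write $h=G_h/\chi_i$. At $o$ we set $\chi_o=1$ and $G_h=h$. For a condition $Q$ belonging to $(i,i')$, let
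$$
\hat Q=\chi_i^q\chi_{i'}^q\,Q.
$$
Each monomial of $\hat Q$ is a product of $q$ of the quantities $\chi_i,G_h$ of $i$ and $q$ of those of $i'$. Let $\chi$ be the vector of all the $\chi_i$. For each $Q$ and each multi-index $\beta$ with $|\beta|=2qm$, we take two more variables $\gamma_{Q\beta},\gamma_{Q\beta}^*$. The \emph{relations} are the polynomials
\begin{equation}\label{rel}
\hat Q^m-\sum_{|\beta|=2qm}\gamma_{Q\beta}\,\chi^\beta,\qquad (1-\gamma_{Q\beta})(1-\gamma_{Q\beta}^*)-1.
\end{equation}
Their purpose is to make $Q$ small wherever $\chi_i$ and $\chi_{i'}$ are largest among the components of $\chi$.

The coordinates $z=(z_1,\dots,z_{n-1})$ are
\begin{equation}\label{coord}
x,\quad y=x^2e,\quad x^2e^*,\quad x\chi_i,\quad xG_h,\quad x\gamma_{Q\beta},\quad x\gamma^*_{Q\beta},
\end{equation}
where $i$ runs over the vertices other than $o$ and $h$ over their registers. Each relation is a polynomial in $z$ and $1/x$. Choose $L$ so large that multiplying the relations by $x^L$ gives polynomials $E(z)$ vanishing at $0$. Let $N=4L+1$, and define
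\begin{gather*}
\psi(z)=\sum_E|E(z)|^2+|xy|^{2N}+\sum_l|z_l|^{8KN},\\
\W=\set{\re w+|w|^2+c\psi(z)<0},\qquad X=\frac{\p}{\p x}.
\end{gather*}
The polynomial $\psi$ is proper and has finitely many critical values, which can be computed. We take a rational $c>0$ such that all of them are less than $1/(4c)$. Then $\W$ is a sublevel set of the plurisubharmonic exhaustion $|w+1/2|^2+c\psi$, at a level above all its critical values. So $\W$ is bounded, connected and pseudoconvex, with smooth real algebraic boundary. It is of finite type by \cite{DF78}. We have $P_\dd=(0,-\dd)$.

\medskip
\noindent{\bf Proof of (a).}
\medskip

We use (\ref{limit}), with $r_k=r$ the polynomial defining $\W$. Fix $d$ and write $\lambda=\lambda_d$. It suffices to show that $\lambda\ge f(\sigma)$. Since $f(\sigma)<1/N$, we may assume that $\lambda\le1/N$.

By semialgebraic choice \cite{vdD}, there are discs $\phi$ as in (\ref{poly}), with $t\ge R_d(\dd)/2$, whose coefficients are semialgebraic in $\dd$. For small $\dd$ the coefficients are Puiseux series. So we may regard $\phi$ as a single polynomial map over the algebraically closed field $\K$ of Puiseux series, with valuation $v(\dd)=1$. Through (\ref{coord}), the variables $x,e,e^*,\chi_i,G_h,\gamma,\gamma^*$ become rational functions of $\z$ over $\K$.

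For $a\in\K$ and $\rho\in\R$, let
$$
v_{a,\rho}\Big(\sum c_p(\z-a)^p\Big)=\min_p\,(v(c_p)+p\rho),
$$
and let $v_{a,\infty}$ be the valuation of the value at $a$. Each $v_{a,\rho}$ is additive on products, so it extends to rational functions.

By Harnack's inequality, $c\psi<-\re w\le3\dd$ along $\phi$ for $|\z|\le1/2$. Cauchy's estimates then give
\begin{equation}\label{bounds}
v_{0,0}(E)\ge\frac12,\qquad v_{0,0}(x)+v_{0,0}(y)\ge\frac1{2N},\qquad v_{0,0}(x)\ge0.
\end{equation}
The polynomial $x(\z)$ has a simple zero at $0$, and $v(x'(0))=\lambda$. Let $\rho_0$ be the maximum of $0$ and the valuations of its nonzero roots. Factoring $x$, we get
\begin{equation}\label{x}
v_{0,\rho}(x)=\lambda+\rho\quad(\rho\ge\rho_0),\qquad v_{0,0}(x)\le\lambda-\rho_0.
\end{equation}
In particular $\rho_0\le\lambda$. The other coordinates (\ref{coord}) vanish to second order at $0$. Hence $e,e^*,\chi_i,G_h,\gamma,\gamma^*$ have no poles in $\mathcal D=\set{v(\z)>\rho_0}$. Moreover $\gamma(0)=0$, and $\chi_i(0)=0$ for $i\ne o$.

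Let $S\subset\mathcal D$ be a finite set containing $0$ and all zeros and poles in $\mathcal D$ of the finitely many nonzero rational functions used below. Let
$$
T=\set{v_{a,\rho}:\ a\in S,\ \rho_0<\rho\le\infty}.
$$
Since $v_{a,\rho}=v_{a',\rho}$ exactly when $v(a-a')\ge\rho$, the set $T$ is a finite tree. Its leaves are the points of $S$, and it has one open end at $\rho=\rho_0$. We write $v(h)$ for the function on $T$ defined by a rational function $h$. It is piecewise linear in $\rho$. Its slope is the number of zeros minus the number of poles of $h$ in the ball $\set{v(\z-a)\ge\rho}$. Thus we have the following rule.

\smallskip
$(*)$ \emph{Near a leaf $a$, the slope of $v(h)$ is the order of $h$ at $a$. At any other point, the slope on the side of smaller $\rho$ is the sum of the slopes on the branches of larger $\rho$.}
\smallskip

A relation $E/x^L$ has no poles in $\mathcal D$, so its slopes are nonnegative. By (\ref{bounds}) and (\ref{x}), on all of $T$,
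$$
v(E/x^L)\ge v_{0,\rho_0}(E/x^L)\ge\frac12-L(\lambda+\rho_0)\ge\frac12-\frac{2L}N>0.
$$
By the second relation in (\ref{rel}), $1-\gamma$ has no zeros in $\mathcal D$. Its value at $0$ is $1$, so it is a product of factors $(1-\z/a)^{\pm1}$ with $v(a)\le\rho_0$. Therefore $v(\gamma)>0$ on $T$. Let $\mu=\min_i v(\chi_i)$, so that $\mu\le v(\chi_o)=0$. The first relation in (\ref{rel}) now gives $v(\hat Q)>2q\mu$.

Call a vertex $i$ \emph{active} at a point of $T$ if $v(\chi_i)=\mu$ there. We have proved that
\begin{equation}\label{active}
v(Q)>0\quad\text{wherever both vertices of $Q$ are active.}
\end{equation}
By continuity the inequality also holds near such a point. In particular, two distinct active vertices are adjacent. As there are no triangles, at most two vertices are active at any point. Near a point where $i$ is active, its registers satisfy $v(e_l^*)=-v(e_l)$ and, if $i\neq o$, $v(g^*)=-v(g)$. These values are finite. Near a point where both ends of an edge are active,
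\begin{equation}\label{trans}
v(\mathbf e')=A\,v(\mathbf e),\qquad v(g')=2v(g)+2b\,v(e_1),
\end{equation}
and $v(\mathbf e)$ passes the test of the edge. Here $\mathbf e=(e_1,\dots,e_k)$.

At the leaf $0$ only $o$ is active. Let $i$ be active at $\xi\in T$. Recording the active vertices along the unique arc from $0$ to $\xi$, we obtain a walk from $o$ to $i$, well defined up to immediate backtracking. Let $(u,s)$ be its final state. Let $\mathcal A$ be the product of the matrices $A^{\pm1}$ along the walk, so that $u=\mathcal Au^0$. Using the registers of $i$, define near $\xi$
$$
V=\mathcal A^{-1}v(\mathbf e),\qquad W=u_1v(g)-v(x)-sV_1.
$$
Note that $v(e_1)=u_1V_1$. By (\ref{step}) and (\ref{trans}), the two ends of an edge give the same $V$ and $W$ near a point where both are active. So $V$ and $W$ are well defined on $T$.

Locally they are linear combinations of functions $v(h)$, so they satisfy the sum rule in $(*)$. Their slopes vanish near each leaf $a\neq0$, since $v(\mathbf e)$, $v(g)$ and $v(x)$ are finite there. The slopes also vanish near the leaf $0$, where $V=v(e)u^0$ and $W=-Kv(e)$. By induction from the leaves, $V$ and $W$ are constant. With $\varepsilon=v(e(0))$, we conclude that at every point of $T$
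$$
v(\mathbf e)=\varepsilon u,\qquad v(x)-(K-s)\varepsilon=u_1v(g)>0.
$$
The last inequality is (\ref{active}) for the condition $g$.

If $\varepsilon>0$, the first identity shows that all these walks are admissible, so $s\le\sigma$. Letting $\xi$ tend to the open end of $T$, we get
$$
(K-\sigma)\varepsilon\le\lambda+\rho_0.
$$
This also holds if $\varepsilon\le0$. Finally, the coefficient of $\z^2$ in $y=x^2e$ has valuation $2\lambda+\varepsilon$. By (\ref{bounds}), (\ref{x}) and $K-\sigma\ge1$,
$$
\frac1{2N}\le(\lambda-\rho_0)+(2\lambda+\varepsilon)\le\lambda\Big(3+\frac1{K-\sigma}\Big).
$$
That is, $\lambda\ge f(\sigma)$.

\medskip
\noindent{\bf Proof of (b): construction of the disc.}
\medskip

Let the run pass through the vertices $i_0=o,i_1,i_2,\dots$. Then
\begin{equation}\label{tail}
0\le\sigma-s_l\le\frac{16}3\,4^{-l}.
\end{equation}
Put $a_0=\infty$ and $a_l=32\cdot4^{-l}$ for $l\ge1$. Fix $J\ge1$ and let $t>0$ be small. We work on the complex disc $U=\set{|\z|<t^{a_{J+1}}}$. The implied constants below may depend on $J$ and on the program, but not on $t$ or $\z$.

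Let
$$
x=t^{K-\sigma}\z,\qquad e=t,\qquad e^*=1/t.
$$
For $0\le l\le J$ we assign a value $h^{(l)}$ to each register $h$ of $i_l$ by
$$
e_p^{(l)}=t^{u_p^l},\qquad g^{(l)}=(t^{s_l-\sigma}\z)^{2^l}.
$$
Starred registers get the reciprocal values. For $l=0$ this agrees with the definition of the registers of $o$. By (\ref{step}), all conditions of the form ``monomial $-1$'' for the pairs $(i_l,i_l)$ and $(i_l,i_{l+1})$ vanish at these values.

We patch the values together with the weights
$$
\omega_0=1,\qquad\omega_l=\omega_{l-1}\cdot(\z t^{-a_l})^{M2^l}.
$$
For a vertex $i$ and a register $h$ of $i$, define
$$
\chi_i=\sum_{l\le J,\ i_l=i}\omega_l,\qquad G_h=\sum_{l\le J,\ i_l=i}\omega_lh^{(l)}.
$$
For $i\ne o$ these are polynomials in $\z$ vanishing at $0$. Also $g^{(0)}(0)=0$. So $\hat Q(0)=0$ for every condition $Q$.

Let $|\z|=t^a$ with $a_{j+1}\le a\le a_j$ and $0\le j\le J$, and put $\kappa=2^{-j}$. We claim that
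\begin{equation}\label{claim}
\norm\chi\approx|\omega_j|,\qquad|\hat Q|\lesssim\norm\chi^{2q}\,t^\kappa.
\end{equation}

We have $|\omega_l/\omega_j|=t^{M\Delta_l}$, where
$$
\Delta_l=\sum_{j<p\le l}2^p(a-a_p)\quad(l\ge j),\qquad
\Delta_l=\sum_{l<p\le j}2^p(a_p-a)\quad(l\le j).
$$
All terms are nonnegative, and
\begin{gather*}
\Delta_l\ge\tfrac34\,2^la\ge24\kappa\quad(l\ge j+2),\qquad\Delta_l\ge12\cdot2^{-l}\quad(l\le j-2),\\
\Delta_{j+1}=2^{j+1}a-16\kappa,\qquad \Delta_{j-1}+\tfrac12\Delta_{j+1}=24\kappa\quad(j\ge1).
\end{gather*}
We draw three consequences.

(i) The inequality $\Delta_l<\kappa$ holds only for $l=j$ and at most one of $l=j\pm1$. Since consecutive vertices of the run are distinct, this proves the first part of (\ref{claim}).

(ii) We have $2^{-l}\le\Delta_l+2\kappa$ for all $l$, and $2^la\le2\Delta_l+32\kappa$ for $l\ge1$. By (\ref{tail}) and the choice of $C$, every register satisfies $|h^{(l)}|\le t^{-C(\Delta_l+\kappa)}$.

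(iii) If $\Delta_l<\kappa$, then $|g^{(l)}|\le t^\kappa$. Indeed, by (\ref{tail}) the exponent of $t$ in $|g^{(l)}|$ is at least $2^l(a-\frac23a_{l+1})$. For $l=j,j+1$ we use $a\ge a_{j+1}$. For $l=j-1$ we use $a>a_j-4^{-j}$.

For a vertex $i$, let $\Delta^i$ be the least $\Delta_l$ with $i_l=i$ and $l\le J$, or $\infty$ if there is none. By (ii), and since $M\ge2C$,
\begin{equation}\label{size}
|\chi_i|,\ |G_h|\lesssim|\omega_j|\,t^{M\Delta^i/2-C\kappa}
\end{equation}
for the registers $h$ of $i$. Let $Q$ belong to $(i,i')$. If $M(\Delta^i+\Delta^{i'})\ge(4C+2)\kappa$, then (\ref{size}) gives (\ref{claim}).

Otherwise $\Delta^i$ and $\Delta^{i'}$ are less than $(4C+2)\kappa/M<\kappa$. By (i), they are attained at indices $l,l'$ which are equal or consecutive. All other terms in the sums for $i$ and $i'$ have $\Delta\ge\kappa$. So for the registers of $i$,
$$
|h^{(l)}|\le t^{-2C\kappa},\qquad \frac{G_h}{\chi_i}-h^{(l)}=O\big(t^{(M/2-6C-2)\kappa}\big)=O\big(t^{(2qC+1)\kappa}\big),
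$$
and likewise for $i'$. Hence $Q$ differs by $O(t^\kappa)$ from its value at the $h^{(l)}$ and $h^{(l')}$. Now either $i=i'$, or $i$ and $i'$ are joined by the edge that the run crosses between these two indices. So that value is zero, unless $Q$ is $g$ or comes from a strict test. In those cases it is at most $t^\kappa$ in modulus, by (iii) and the definition of a run. This proves (\ref{claim}).

\medskip
\noindent{\bf Proof of (b): solving the relations.}
\medskip

Let $\tilde\chi=t^{32M}\chi$. The exponent of $t$ in $t^{32M}|\omega_j|$ is
$$
M\Big(32\kappa+a\sum_{1\le p\le j}2^p\Big)\in[32M\kappa,96M\kappa].
$$
So $t^{96M\kappa}\lesssim\norm{\tilde\chi}\lesssim1$. Consider the holomorphic function $F=t^{64Mqm}\hat Q^m/\z$. For $j\ge1$ we have $|\z|\ge t^{16\kappa}$, and (\ref{claim}) gives
$$
|F|\lesssim\norm{\tilde\chi}^{2qm}t^{(m-16)\kappa}\lesssim\norm{\tilde\chi}^{2qm+2}.
$$
On the central disc $j=0$ we have $\norm{\tilde\chi}\approx t^{32M}$, so the final bound holds there too, by the maximum principle.

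We use Skoda's division theorem \cite[Th\'eor\`eme 1]{Skoda} in one variable, with his parameter $\alpha=2$ and the subharmonic weight $(p-1)\log\norm{\tilde\chi}^2$, $p\ge1$. It says that every holomorphic $F$ on $U$ for which the integral on the right below is finite can be written as $F=\sum F_i\tilde\chi_i$, with $F_i$ holomorphic and
$$
\sum_i\int_U|F_i|^2\norm{\tilde\chi}^{-2p-2}\le2\int_U|F|^2\norm{\tilde\chi}^{-2p-4}.
$$
We apply this successively for $p=2qm,\dots,1$. Since $\norm{\tilde\chi}\lesssim1$, we obtain
$$
F=\sum_{|\beta|=2qm}F_\beta\,\tilde\chi^\beta,\qquad\int_U|F_\beta|^2\lesssim\text{area}(U).
$$
So $|F_\beta|\lesssim1$ on the concentric disc $U'$ of half the radius. Set
$$
\gamma_{Q\beta}=\z F_\beta,\qquad\gamma^*_{Q\beta}=1-(1-\gamma_{Q\beta})^{-1}.
$$
These functions vanish at $0$ and tend to $0$ uniformly on $U'$ as $t\to0$. All the relations (\ref{rel}) vanish identically.

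Thus (\ref{coord}) defines a holomorphic map $z(\z)$ on $U'$, along which every $E$ vanishes. All its coordinates except $x$ vanish to second order at $0$. By (\ref{size}), $|\chi_i|$ and $|G_h|$ are $O(t^{-32M-C})$, so all the coordinates are $O(t)$ by the choice of $K$. Let
$$
\dd=t^{2N(3(K-\sigma)+1)}.
$$
Then $|xy|^{2N}=\dd|\z|^{6N}=o(\dd)$ and $|z_l|^{8KN}=o(\dd)$ on $U'$. Hence the disc $(z(\z),-\dd)$, $\z\in U'$, lies in $\W$ for small $t$. Therefore
$$
F_K(P_\dd,X)\le2\,t^{-(K-\sigma)-a_{J+1}}.
$$
We let $t\to0$ and then $J\to\infty$, and get $\lambda(P,X)\le f(\sigma)$.
\end{proof}

\section{Construction of a domain with a transcendental exponent}

All our programs have the same shape. An \emph{instruction} is a weight, a matrix and a test. Given a finite set $\Lambda$ of instructions, the vertices are $o$ and the pairs $(p,\alpha)\in(\Z/4\Z)\times\Lambda$. There is an edge from $o$ to each $(1,\alpha)$, and an edge from each $(p,\alpha')$ to each $(p+1,\alpha)$. These edges carry the instruction $\alpha$. The graph is bipartite and has no multiple edges, and every sequence of instructions gives a forward walk.

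Note that $f$ is a decreasing M\"obius function with rational coefficients. So $\Q(f(\sigma))=\Q(\sigma)$.

\begin{theorem}
There is a smoothly bounded pseudoconvex domain of finite type, of the form {\rm(\ref{form})}, and a complex tangential vector $X$ at $P=0$ such that
$$
F_K(P_\dd,X)=\dd^{-\lambda+o(1)}
$$
with $\lambda$ transcendental.
\end{theorem}

\begin{proof}
We use vectors $u=(2^{-j},4^{-j},4^{-j}n_1,4^{-j}n_2)$, with $n_1=n_2=1$ at the start. There are two instructions, both of which increase $j$ by one:
\begin{itemize}
\item weight $1$, no test, and $(n_1,n_2)\mapsto(n_1+1,n_2)$;
\item weight $2$, test $n_1=n_2$, and $(n_1,n_2)\mapsto(n_1+1,2n_2)$.
\end{itemize}
Both act on $u$ by invertible linear maps. Every state of an admissible walk satisfies, for some integer $l\ge0$,
$$
n_1=j+1,\qquad n_2=2^l,\qquad s=\frac43(1-4^{-j})+\sum_{0\le i<l}4^{1-2^i}.
$$
Indeed, these identities are preserved by admissible crossings in both directions. The second instruction cannot be crossed backward when $l=0$, because $n_1$ is an integer. Hence
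$$
s<\sigma:=\frac43+4\sum_{i=0}^\infty4^{-2^i}.
$$
The forward walk that uses the second instruction whenever possible has $n_2\le2(j+1)$. It is a run with $B=2$, and its value is $\sigma$. By Proposition \ref{main}, $\lambda(P,X)=f(\sigma)$. The number $\sum4^{-2^i}$ is transcendental by Kempner's theorem \cite{Kempner}.
\end{proof}

By (\ref{limit}), the exponent of this domain is approached by polynomial discs. Since each $\lambda_d$ is rational, it is not attained by discs of any bounded degree.

\begin{theorem}
For every number field $\mathbb F\subset\R$ there is a smoothly bounded domain of the form {\rm(\ref{form})} and a vector $X$ with $\Q(\lambda(0,X))=\mathbb F$.
\end{theorem}

\begin{proof}
Since $\mathbb F$ is dense in $\mathbb F\otimes\R$, it has a generator $\sigma$ that is larger than its other real conjugates. We multiply it by a large integer and add a rational number, so that $\sigma\in[4/3,16/3]$ and the other real conjugates are negative. Let $H$ be a negative multiple of its minimal polynomial, with integer coefficients. Then $H(s)>0$ implies $s<\sigma$, and $H(s)\approx\sigma-s$ on $[0,\sigma]$.

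Let $u$ consist of $2^{-j}$, followed by $2^{-j}$ times the coefficients of the polynomial
$$
H_j(Y)=4^jH(s+4^{-j}Y).
$$
For each $b\in\set{1,2,3,4}$ there is one instruction. It has weight $b$, tests that $H_j(b)>0$, and replaces $H_j(Y)$ by $4H_j(b+Y/4)$. The test says that $H(s)>0$ at the head of the edge. So all admissible walks have $s<\sigma$.

Write $\sigma=\sum_{j\ge0}b_j4^{-j}$ with $b_j\in\set{1,2,3,4}$. Along the corresponding forward walk, $\sigma-s_j\approx4^{-j}$. So the coefficients of $H_j$ are bounded, and $H_j(b_j)$ is bounded below by a positive constant. If we take $B$ large and multiply the tests by a large integer, this walk is a run. Proposition \ref{main} gives $\lambda(0,X)=f(\sigma)$.
\end{proof}

\begin{theorem}
There is no algorithm which, given a smoothly bounded domain of the form {\rm(\ref{form})}, a coordinate vector $X$ and a rational number, decides whether $\lambda(0,X)$ equals that number.
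\end{theorem}

\begin{proof}
Let $H(n_1,\dots,n_l)$ be a polynomial with integer coefficients. Let $u$ consist of $2^{-j}$, followed by $\tau^j$ times each monomial of degree at most $\deg H$ in $n_1,\dots,n_l$. We start with $n_1=\dots=n_l=0$. The instructions of weight $1$ have no test and change one $n_i$ by $\pm1$. There is one instruction of weight $2$, which tests that $H(n_1,\dots,n_l)=0$ and leaves the $n_i$ unchanged. All of them act linearly and invertibly on $u$. We take a rational $\tau>0$ so small that their matrices have norm $1/2$ for $\norm\cdot_\infty$, and we take $B=1$. Then every infinite admissible forward walk is a run.

If $H$ has no integer zero, then no admissible walk crosses an edge of weight $2$. So $s=\frac43(1-4^{-j})$ in every state, and Proposition \ref{main} gives $\lambda(0,X)=f(4/3)$. If $H$ has an integer zero, then some run has value greater than $4/3$, and $\lambda(0,X)<f(4/3)$.

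The domain and the rational number $f(4/3)$ are computable from $H$. By Matiyasevich's theorem \cite{Mat}, no algorithm decides whether $H$ has an integer zero.
\end{proof}

\end{document}
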